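\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\sa}{\mathsf a}
\newcommand{\sy}{\mathsf y}
\newcommand{\Li}{{\rm Li}_2}
\newcommand{\Proof}{\noindent\underline{\em Proof:}\quad}

\begin{document}

\begin{center}
{\Large Free energy of the colored six-vertex model}\\[2mm]
{\Large from its duality with the Macdonald process}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compute the free energy of the colored stochastic six-vertex model, the ferroelectric vertex model of $U_q(\widehat{\mathfrak{gl}}_n)$, for any number of colors, any densities and any external fields. At finite size and for ordered fields, the leading eigenvalue of the twisted transfer matrix is read off from a real Gelfand-Tsetlin pattern which maximizes the classical action of the Macdonald process. In the thermodynamic limit the pattern becomes a limit shape with an explicit dilogarithmic surface tension. This surface tension comes from a crystallization theorem for the classical Ruijsenaars-Schneider model, which we prove using its Lax matrix and circular symmetrization. Arbitrary fields are reduced to ordered ones by an explicit rule of sorting and merging the colors. No assumption on Bethe roots is made.
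\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The free energy in external fields is the basic quantity of a two-dimensional vertex model. Its Legendre transform is the surface tension, and for stochastic weights it generates the large deviations of the currents. For the six-vertex model the Bethe ansatz leads to a linear integral equation on a complex contour \cite{SYY}. The ferroelectric regime, which contains the stochastic six-vertex model \cite{GS}, was analyzed in \cite{BS,NK,RS}, and the current statistics of TASEP on a ring was found in \cite{DL}. Such derivations require knowing which solution of the Bethe equations gives the leading eigenvalue, and where its roots lie. This has been controlled in several cases, for instance for $\Delta<1$ without horizontal field \cite{DKKMT}, for the five-vertex model \cite{GKW}, and for square ice in a range of fields \cite{BO}.

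Much less is known for the model with $n$ colors \cite{PS,BW}, whose continuous time limit is the multispecies ASEP. The nested Bethe equations are available \cite{AKSS}, but they involve $n-1$ coupled families of complex roots. For $n\ge3$ we know of no formula, rigorous or not, for the ferroelectric free energy in general fields.

Gorsky, Vasilyev and Zotov \cite{GVZ} proposed to view the relations between stochastic vertex models and Macdonald processes as instances of the quantum-quantum (QQ) and quantum-classical (QC) dualities between spin chains and the Ruijsenaars-Schneider (RS) model. They asked how the currents and the jamming transitions appear on the RS side, and what becomes of the duality for a large number of particles. Here we use the duality to compute the free energy of the colored model, which gives an answer to these questions for the ring.

Let $t=e^{-\tau}\in(0,1)$ be the asymmetry parameter. Put
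\begin{equation}\label{g}
g(x)=\Li(e^{-x})-\Li(te^{-x})=\sum_{k\ge1}\frac{1-t^k}{k^2}\,e^{-kx},\qquad x\ge0,
\end{equation}
\begin{equation}\label{sigma}
\phi(D;\al,\be)=g(D)+g(D+\al+\be)-g(D+\al)-g(D+\be),\qquad
\sigma(\al,\be)=\sum_{k\ge0}\phi\big(k(\al+\be+\tau);\al,\be\big).
\end{equation}
The results are the following.
\begin{itemize}
\item For every size, all inhomogeneities in the stochastic range and ordered twists, the logarithm of the leading eigenvalue is the difference of two row sums of a real Gelfand-Tsetlin pattern. The pattern is any maximizer of an explicit sum of dilogarithms (Theorem \ref{th1}).
\item Among all pairs of long interlacing rows with given mean gaps $\al,\be$, the periodic pair asymptotically maximizes the classical RS action. The maximal action per particle is $\sigma(\al,\be)$ (Theorem \ref{th2}).
\item The free energy per vertex converges. The limit is an explicit linear functional of the limit shape in a triangle with surface tension $\sigma$. The densities and the fields enter through the boundary values of the limit shape. For ordered fields the number of colors may grow with the size (Theorem \ref{th3}). For a fixed number of colors the fields are arbitrary (Theorem \ref{th4}).
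\end{itemize}

Several ingredients come from earlier work. The positive polynomial solution of the qKZ equations is due to \cite{CGW,CMW}. That semiclassical limits of such solutions give Bethe vectors is the principle of \cite{RV}, and the spectrally dual Bethe equations are those of \cite{GK}. The selection of a real positive solution by the Perron-Frobenius theorem has a precedent in the quantum cohomology of flag varieties \cite{Ri}. Freezing of Macdonald and Jack processes at a fixed number of particles appears in \cite{BC,GM}. The action of two rows generates the discrete time RS map of \cite{NRK}, and our bound on its spectrum is modeled on the Thouless formula and the inequality of \cite{DS}. The passage to a limit shape follows the general scheme of \cite{CKP}. The merging of colors is a counterpart of the phase separation in \cite{BD}.

Section 2 defines the model and recalls the facts on Macdonald polynomials that we use. Section 3 treats finite systems. Section 4 proves crystallization, and Section 5 computes the free energy. Some open questions are listed in the Conclusion. An extremal problem of potential theory, needed in Section 4, is solved in Appendix A.

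\section{Colored six-vertex model and Macdonald process}

\subsection{Colored six-vertex model}

The colors are $1,\dots,n$, and $c$ is called stronger than $c'$ if $c<c'$. Holes count as a color, so $n=2$ is the usual six-vertex model. Fix multiplicities $m_c\ge1$ with $\sum_c m_c=L$. The state space has a basis $e_\eta$ indexed by the words $\eta=(\eta_1,\dots,\eta_L)$ with $m_c$ letters $c$.

\paragraph{R-matrix.} Let $s_i$ exchange the letters $i$ and $i+1$, and put
\begin{equation}\label{R}
\check R_i(b)=1+b\,(T_i-t),\qquad
T_ie_\eta=\begin{cases}t\,e_{s_i\eta},&\eta_i\le\eta_{i+1},\\ e_{s_i\eta}+(t-1)e_\eta,&\eta_i>\eta_{i+1}.\end{cases}
\end{equation}
For $0<b<1$ this matrix is stochastic. It exchanges two different letters with probability $b$ if the stronger one is on the right, and with probability $tb$ otherwise. For $n=2$ these weights have $\Delta=(1+t)/(2\sqrt t)$, which takes all values in $(1,\infty)$.

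\paragraph{Transfer matrix.} Write $L=N+M$ with $N,M\ge1$. Take $N$ vertical lines with parameters $z_j$ and $M$ horizontal lines with parameters $w_k$, where $w_k>z_j>0$ for all $j,k$. Given twists $a_1,\dots,a_n\in\mathbb R$, define
$$
\Omega\, e_{(\eta_1,\dots,\eta_L)}=e^{a_{\eta_1}}e_{(\eta_2,\dots,\eta_L,\eta_1)},\qquad b_{kj}=\frac{w_k-z_j}{w_k-tz_j},
$$
\begin{equation}\label{K}
K=\Omega^M\,\mathcal R_M\cdots\mathcal R_1,\qquad
\mathcal R_k=\check R_k(b_{k1})\check R_{k+1}(b_{k2})\cdots\check R_{k+N-1}(b_{kN}).
\end{equation}
This is a rectangle of $MN$ vertices with paths going up and left, whose top and left outputs feed the next rectangle. Thus $K$ is the transfer matrix on the cylinder $\mathbb Z^2/\mathbb Z(N,M)$.

The matrix $K$ is nonnegative. One step can rotate the word by $M$ places, either directly or after any single $s_i$, so $K$ is irreducible. We denote its Perron-Frobenius eigenvalue by $\Lambda$. As a function of the twists, $\log\Lambda$ is the joint scaled cumulant generating function of the currents of all colors through the seam.

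\paragraph{Fields.} The homogeneous model has $z_j=1$ and $w_k=w>1$, so that $b=(w-1)/(w-t)$ is an arbitrary number in $(0,1)$. Giving the weight $e^{h_c}$ to each horizontal edge of color $c$ is equivalent, by a diagonal conjugation, to taking $a_c=Nh_c$. Fields on vertical edges reduce to these, since every translate of the cut carries exactly $m_c$ edges of color $c$. The free energy per vertex is $(MN)^{-1}\log\Lambda$.

We write $A=(A_1,\dots,A_L)$ for the list in which $a_1$ is repeated $m_1$ times, then $a_2$ is repeated $m_2$ times, and so on. The twists are called \emph{ordered} if $a_1\ge\dots\ge a_n$.

\subsection{Macdonald process}

\paragraph{qKZ equations.} Let $0<q<1$, and let $\la$ have $m_c$ parts equal to $\la^{(c)}$, where $\la^{(1)}>\dots>\la^{(n)}\ge0$. By \cite{CGW} and \cite[Section 1]{CMW} there is a vector $f(x_1,\dots,x_L)$ with the following properties. Its components are polynomials with nonnegative coefficients. Their sum is the Macdonald polynomial $P_\la(x;q,t)$. Finally,
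\begin{equation}\label{qkz}
f(\dots,x_{i+1},x_i,\dots)=\check R_i\Big(\frac{x_{i+1}-x_i}{x_{i+1}-tx_i}\Big)f(x),\qquad
f(x_2,\dots,x_L,x_1/q)=\Omega f(x),
\end{equation}
where the twists in $\Omega$ are $e^{a_c}=q^{-\la^{(c)}}$.

\paragraph{Branching rule.} Write $|\la|$ for the sum of the entries of a row. By \cite[VI.6--7]{Mac},
\begin{equation}\label{br}
P_\la(x)=\sum\prod_{k=1}^L\psi_{\la^k/\la^{k-1}}\,x_k^{|\la^k|-|\la^{k-1}|},
\end{equation}
where the sum is over integer Gelfand-Tsetlin patterns with top row $\la^L=\la$, and
$$
\psi_{\la/\mu}=\prod_{i\le j}\frac{\varphi(q^{\mu_i-\mu_j}t^{j-i})\,\varphi(q^{\la_i-\la_{j+1}}t^{j-i})}{\varphi(q^{\la_i-\mu_j}t^{j-i})\,\varphi(q^{\mu_i-\la_{j+1}}t^{j-i})},\qquad \varphi(u)=\frac{(tu;q)_\infty}{(qu;q)_\infty}.
$$
The normalized terms of (\ref{br}) form the ascending Macdonald process \cite{BC} conditioned on its top row.

\paragraph{Classical action.} Two real interlacing rows $\la_1\ge\mu_1\ge\la_2\ge\mu_2\ge\cdots$ have the sequence of gaps
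$$
(d_1,d_2,d_3,\dots)=(\al_1,\be_1,\al_2,\dots),\qquad \al_i=\la_i-\mu_i,\quad \be_i=\mu_i-\la_{i+1}.
$$
For $r<s$ of opposite parity put
$$
\phi_{rs}=\phi\Big(\sum_{r<j<s}(d_j+\tau/2);\,d_r,d_s\Big).
$$
Since $g$ is positive, decreasing and convex, and $g(x)\le g(0)e^{-x}$,
\begin{equation}\label{decay}
0\le\phi_{rs}\le g(0)\,t^{(s-r-1)/2}.
\end{equation}
Let $F^+(\la,\mu)$ be the sum of the $\phi_{rs}$ with $r$ odd, and let $F^-(\la,\mu)$ be the sum with $r$ even.

Denote by $GT(A)$ the polytope of real patterns $y=(y^k_i)_{1\le i\le k\le L}$ with $y^k_i\ge y^{k-1}_i\ge y^k_{i+1}$ and $y^L=A$. On it define
\begin{equation}\label{S}
\cS(y)=\sum_{k=2}^LF^+(y^k,y^{k-1}),\qquad
\cS_x(y)=\cS(y)+\sum_{k=1}^L\big(|y^k|-|y^{k-1}|\big)\log x_k .
\end{equation}

\section{Quantum-classical duality for the leading eigenvalue}

\begin{theor}\label{th1}
Let the twists be ordered, and let $x=(z_1,\dots,z_N,w_1,\dots,w_M)$. Then every maximizer $y$ of $\cS_x$ on $GT(A)$ satisfies
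\begin{equation}\label{main1}
\log\Lambda=|y^L|-|y^N|.
\end{equation}
\end{theor}

\begin{example}\rm
Take $N=M=1$, $x=(1,w)$ and $A=(a,0)$ with $a>0$. The pattern has two gaps with $\al+\be=a$, and its critical point is given by
$$
w=\frac{(1-e^{-\al})(1-te^{-\be})}{(1-te^{-\al})(1-e^{-\be})}.
$$
The characteristic equation of $K$ is $(\Lambda-tb)(\Lambda-be^a)=(1-b)(1-tb)e^a$. For $\Lambda=e^\al$ the two equations coincide.
\end{example}

More generally, put $Q_k(\zeta)=\prod_i(\zeta-t^ie^{y_i^k})$. An interior critical point of $\cS_x$ satisfies
$$
\frac{Q_{k+1}(\zeta)\,Q_k(t\zeta)\,Q_{k-1}(\zeta/t)}{Q_{k+1}(t\zeta)\,Q_k(\zeta/t)\,Q_{k-1}(\zeta)}=-\frac{x_{k+1}}{x_k}\qquad\mbox{at the zeros of }Q_k,\quad 1\le k<L.
$$
These are the Bethe equations of the spectrally dual chain, in which twists and inhomogeneities are exchanged. So the leading state is described by real dual roots. We will not need these equations.

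\subsubsection*{\underline{Auxiliary Lemma}}

\begin{lemma}\label{L1}
Let $A_1\ge\dots\ge A_L\ge0$, $q=e^{-\eps}$ and $\la_i=\lfloor A_i/\eps\rfloor$. Then $\eps\log P_\la(x)\to\max_{GT(A)}\cS_x$ as $\eps\to0$, locally uniformly in $x\in(0,\infty)^L$.
\end{lemma}

\Proof We have
$$
\eps\log\varphi(u)=\sum_{k\ge1}\frac{\eps(q^k-t^k)}{k(1-q^k)}\,u^k.
$$
For $q>t$ the coefficients lie in $[0,k^{-2}]$, and they tend to $(1-t^k)/k^2$. Hence $\eps\log\varphi(e^{-x})\to g(x)$ uniformly on $[0,\infty)$. Therefore $\eps$ times the logarithm of a term of (\ref{br}) differs by $o(1)$ from $\cS_x$ of the pattern multiplied by $\eps$. The number of terms is polynomial in $1/\eps$. Limits of rescaled patterns lie in $GT(A)$, and every $y\in GT(A)$ is the limit of $\eps\lfloor y/\eps\rfloor$. $\blacksquare$

\subsubsection*{\underline{Proof of Theorem \ref{th1}}}

If $a_c=a_{c+1}$, forgetting the difference between these two colors maps the model to one with $n-1$ colors. The positive left eigenvector pulls back, so $\Lambda$ is unchanged. Adding a constant to all twists adds $M$ times this constant to both sides of (\ref{main1}). We may thus assume $a_1>\dots>a_n\ge0$.

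Take $q$ and $\la$ as in Lemma \ref{L1}. Use (\ref{qkz}) to move the variables $w_k$ to the left of the $z_j$, and then around the ring. This gives
$$
f(z,e^\eps w)=K_\eps(z,w)\,f(z,w),
$$
where $K_\eps$ is the matrix (\ref{K}) with twists $\eps\la^{(c)}\to a_c$.

Let $\ell$ be the positive left eigenvector of $K$, and fix $\delta>0$. For all sufficiently small $|s|$ and $\eps$ we have $e^{-\delta}K\le K_\eps(z,e^sw)\le e^{\delta}K$ entrywise. Since $f$ is nonnegative,
\begin{equation}\label{pf}
e^{-\delta}\Lambda\le\frac{\ell f(z,e^{s+\eps}w)}{\ell f(z,e^sw)}\le e^{\delta}\Lambda .
\end{equation}
The ratio $\ell f/P_\la$ lies between the smallest and the largest entry of $\ell$. By Lemma \ref{L1}, $\eps\log\ell f(z,e^sw)$ therefore converges to
$$
S(s)=\max_{y\in GT(A)}\big[\cS_x(y)+s(|y^L|-|y^N|)\big].
$$
Iterating (\ref{pf}) gives $|S(s)-S(0)-s\log\Lambda|\le\delta|s|$ for small $s$. Hence $S'(0)=\log\Lambda$. A maximizer of $\cS_x$ gives an affine minorant of $S$ which touches it at $s=0$. Its slope $|y^L|-|y^N|$ must equal $S'(0)$. $\blacksquare$

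\medskip
The proof of Lemma \ref{L1} also shows that the rescaled Macdonald process concentrates on the maximizers. Thus $\eps(|\la^L|-|\la^N|)$ converges to $\log\Lambda$ in probability.

\section{Crystallization in the classical RS model}

For a sequence of gaps put $E=\frac12(F^++F^-)=\frac12\sum\phi_{rs}$. This quantity does not change when the sequence is reversed. By (\ref{decay}), cutting the sequence in two changes $F^\pm$ and $E$ by $O(1)$. In this section $C$ and the constants in $O(1)$ depend only on $t$.

\begin{theor}\label{th2}
Consider sequences of nonnegative gaps $(\al_1,\be_1,\dots,\al_m,\be_m)$ with $m\to\infty$, such that $\frac1m\sum\al_i\to\al<\infty$ and $\frac1m\sum\be_i\to\be<\infty$. Then
\begin{equation}\label{main2}
\limsup E/m\le\sigma(\al,\be).
\end{equation}
For the periodic sequences $\al_i=\al$, $\be_i=\be$, both $E/m$ and $F^+/m$ converge to $\sigma(\al,\be)$. The function $\sigma$ is bounded, continuous and concave on $[0,\infty)^2$.
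\end{theor}

The function $E$ is not concave in the gaps, so (\ref{main2}) is not a case of Jensen's inequality. The proof uses the integrability of the map generated by $E$.

\subsubsection*{\underline{Auxiliary Lemmas}}

Introduce
$$
\Phi_0(\la)=\sum_{i\le j}g\big(\la_i-\la_j+(j-i)\tau\big),\qquad
\Phi_1(\la)=\sum_{i<j}g\big(\la_i-\la_j+(j-i-1)\tau\big),
$$
$$
\Gamma(\la,\mu)=\sum_{i\le j}g\big(\la_i-\mu_j+(j-i)\tau\big)+\sum_{i<j}g\big(\mu_i-\la_j+(j-i-1)\tau\big).
$$
Expanding each $\phi_{rs}$ into its four terms, we find
\begin{equation}\label{gauge}
F^+=\Phi_1(\la)+\Phi_0(\mu)-\Gamma+O(1),\qquad F^-=\Phi_0(\la)+\Phi_1(\mu)-\Gamma+O(1).
\end{equation}
The errors consist of terms containing the first or the last of the interlacing points. Hence $E=W+O(1)$, where
$$
W(\la,\mu)=\tfrac12(\Phi_0+\Phi_1)(\la)+\tfrac12(\Phi_0+\Phi_1)(\mu)-\Gamma(\la,\mu).
$$
For a probability measure $\nu$ on the unit circle define
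\begin{equation}\label{V}
V_\nu(z)=\int\log\Big|\frac{1-tzx}{1-zx}\Big|\,d\nu(x).
\end{equation}

\begin{lemma}\label{L2}
Let $\la_1>\dots>\la_m$ and $0<u<1$. Let $\mu$ maximize $W(\la,\mu)+(|\la|-|\mu|)\log u$ subject to $\la_1\ge\mu_1\ge\dots\ge\la_m\ge\mu_m$. Then there is a probability measure $\nu$ on the unit circle such that
$$
|\la|-|\mu|=mV_\nu(u),\qquad
mV_\nu(z)\le\frac{\la_1-\la_m}{2}+\log\frac{C_u\,m}{1-|z|}\quad\mbox{for }|z|<1,
$$
where $C_u$ depends only on $u$ and $t$.
\end{lemma}

\Proof \underline{1. The maximizer is interior.} The terms of $W$ containing $\mu_m$ have bounded sum. So a maximizer exists, and it satisfies $\al_m\log(1/u)\le C$.

Near zero, $g(x)=g(0)+x\log x+O(x)$. The only terms of $W$ which can be singular in $\mu$ are $-g(\al_j)$, $-g(\be_j)$ and $\frac12g(\be_j+\al_{j+1})$. Each gap occurs in at most one term of the last type. If some gaps vanish, move $\mu$ a distance $\delta$ towards an interior point. This increases $W$ by $c\,\delta\log(1/\delta)+O(\delta)$ with $c>0$, which contradicts maximality.

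\underline{2. The critical equations.} Put $\xi_i=t^ie^{\la_i}$ and $\chi_j=t^je^{\mu_j}$, and define the positive numbers
$$
\pi_j=\prod_{k\ne j}\frac{\chi_j-t\chi_k}{\chi_j-\chi_k},\qquad
\pi'_j=\prod_{k\ne j}\frac{t\chi_j-\chi_k}{\chi_j-\chi_k},
$$
$$
v_j=\sqrt{(1-t)\chi_j\pi_j},\qquad v'_j=\sqrt{(1-t)t^{1-m}\chi_j\pi'_j}.
$$
We have $g'(x)=\log\frac{1-e^{-x}}{1-te^{-x}}$. Consequently
$$
-\frac{\partial\Gamma}{\partial\mu_j}=\log\Big(t^{m-j}\prod_i\frac{\chi_j-\xi_i}{t\chi_j-\xi_i}\Big),\qquad
\frac{\partial(\Phi_0+\Phi_1)(\mu)}{\partial\mu_j}=\log\Big(t^{2j-m-1}\frac{\pi'_j}{\pi_j}\Big).
$$
The equations $\partial W/\partial\mu_j=\log u$ become
$$
t^{(m-1)/2}\sqrt{\pi'_j/\pi_j}\;\prod_i\frac{\chi_j-\xi_i}{t\chi_j-\xi_i}=u .
$$
In terms of the function
$$
G(\zeta)=\prod_i\frac{\zeta-\xi_i}{\zeta-\chi_i}=1-\sum_j\frac{r_j}{\zeta-\chi_j}
$$
they read
\begin{equation}\label{crit}
r_j=u\,v_jv'_j\,G(t\chi_j)=u\,v_jv_j'\Big(1+\sum_i\frac{r_i}{\chi_i-t\chi_j}\Big).
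\end{equation}

\underline{3. The Lax matrix.} Let
$$
\cL_{ij}=\frac{v_iv'_j}{\chi_i-t\chi_j}.
$$
This is the RS Lax matrix at zero momenta. It is real orthogonal. Indeed,
$$
\prod_k\frac{\zeta-t\chi_k}{\zeta-\chi_k}=1+\sum_i\frac{v_i^2}{\zeta-\chi_i}.
$$
Setting $\zeta=t\chi_j$ gives $\sum_iv_i^2/(\chi_i-t\chi_j)=1$ for all $j$, so different columns of $\cL$ are orthogonal. The derivative at the same point gives $\sum_iv_i^2/(\chi_i-t\chi_j)^2=(v'_j)^{-2}$, so the columns have unit length.

With $\chi={\rm diag}(\chi_j)$ we have $\chi\cL-t\cL\chi=v\,v'^{\,T}$. Thus $\chi^{-1}(1-tz\cL)\chi=1-z\cL+z\chi^{-1}v\,v'^{\,T}$, and for $|z|<1$
\begin{equation}\label{det}
\frac{\det(1-tz\cL)}{\det(1-z\cL)}=1+z\,v'^{\,T}(1-z\cL)^{-1}\chi^{-1}v.
\end{equation}
Let $\nu$ be the empirical measure of the eigenvalues of $\cL$. By (\ref{crit}), the row vector with entries $r_j/(uv_j)$ equals $v'^{\,T}(1-u\cL)^{-1}$. Hence
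$$
e^{|\la|-|\mu|}=G(0)=1+\sum_j r_j/\chi_j
$$
is the value of (\ref{det}) at $z=u$. This is the first claim.

Since $\chi_{j+1}<t\chi_j$, we have $\pi_j\le t^{j-1}/(t;t)_\infty$ and $\pi'_j\le t^{m-j}/(t;t)_\infty$. It follows that $(v_j/\chi_j)^2\le Ce^{-\mu_j}$ and $(v'_j)^2\le Ce^{\mu_j}$. By orthogonality of $\cL$, the modulus of (\ref{det}) is at most
$$
1+\frac{Cm\,e^{(\mu_1-\mu_m)/2}}{1-|z|}.
$$
As $\mu_1-\mu_m\le\la_1-\la_m+\al_m$, the second claim follows. $\blacksquare$

\medskip
The extremal potentials are expressed through theta functions. For $\ga>0$ put $\omega=\ga+\tau$ and
\begin{equation}\label{U}
\vartheta(\zeta)=\prod_{k\ge0}(1-e^{-\zeta-k\omega})(1-e^{\zeta-(k+1)\omega}),\qquad U(\zeta)=\frac{\vartheta(\zeta)}{\vartheta(\ga-\zeta)}.
\end{equation}
Differentiating (\ref{sigma}) gives, for $0<\al<\ga$,
\begin{equation}\label{dsigma}
-\frac{d}{d\al}\,\sigma(\al,\ga-\al)=\sum_{k\ge0}\big[g'(k\omega+\al)-g'(k\omega+\ga-\al)\big]=\log U(\al).
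\end{equation}
Since $g'$ is strictly increasing, $U$ maps $[0,\ga/2]$ increasingly onto $[0,1]$. Denote the inverse function by $\al_\ga(u)$.

\begin{lemma}\label{L3}
If $V_\nu(z)\le\ga/2$ for all $|z|<1$, then $V_\nu(u)\le\al_\ga(u)$ for all $0<u<1$.
\end{lemma}

The proof is given in Appendix A.

\subsubsection*{\underline{Proof of Theorem \ref{th2}}}

The series (\ref{sigma}) converges uniformly, so $\sigma$ is bounded and continuous. The statement on periodic sequences follows from the definitions.

To prove (\ref{main2}) we may assume $\al\le\be$, after reversing the sequences if necessary. By continuity we may assume that all gaps are positive. Deleting $\be_m$ changes $E$ by $O(1)$ and leaves two rows $\la,\mu$ of length $m$. Put $\ga=\al+\be$; if $\al=\be=0$, take any $\ga>0$. Define
$$
\Psi_m(u)=\frac1m\max_{\mu'}\big[W(\la,\mu')+(|\la|-|\mu'|)\log u\big],
$$
with the maximum taken as in Lemma \ref{L2}.

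The function $\Psi_m$ is convex in $\log u$. At points of differentiability $u\Psi_m'(u)=(|\la|-|\mu'|)/m$ for a maximizer $\mu'$. By Lemma \ref{L2} this equals $V_{\nu_m}(u)$ for some measure $\nu_m$, which depends on $u$. For fixed $u$, the same lemma shows that every weak limit $\nu$ of the $\nu_m$ has $V_\nu\le\ga/2$ in the unit disc. So Lemma \ref{L3} gives
$$
\limsup_{m\to\infty} u\Psi'_m(u)\le\al_\ga(u)\qquad\mbox{for almost every }u\in(0,1).
$$
We also have the bound $u\Psi'_m(u)\le\log\frac{1+u}{1-u}$. Moreover $\Psi_m(0+)=W(\la,\la)/m=O(1/m)$, because $E=0$ when all $\al_i$ vanish. Fatou's lemma and (\ref{dsigma}) now give, for $0<\al'<\ga/2$,
$$
\limsup\Psi_m\big(U(\al')\big)\le\int_0^{U(\al')}\al_\ga(u)\,\frac{du}{u}=\sigma(\al',\ga-\al')+\al'\log U(\al').
$$
Taking $\mu'=\mu$ in the definition of $\Psi_m$, we get
$$
\limsup E/m\le\sigma(\al',\ga-\al')+(\al'-\al)\log U(\al').
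$$
Let $\al'\to\al$. The last term tends to zero, also when $\al=0$, since $U$ has a simple zero at the origin. This proves (\ref{main2}).

Concavity of $\sigma$ follows by applying (\ref{main2}) to a concatenation of two periodic sequences. $\blacksquare$

\section{Free energy of the colored model}

In this section the model is homogeneous, $w>1$ is fixed, $L\to\infty$ and $M/L\to\kappa\in(0,1)$.

\subsection{Ordered fields}

Let $\triangle=\{(s,r):s,r>0,\ s+r<1\}$, and let $\sa$ be a bounded nonincreasing function on $(0,1)$. Call a function $\sy$ on $\triangle$ \emph{admissible} if it is nonincreasing in $s$, nondecreasing in $r$, and
$$
\sa(1-r)\le\sy(s,r)\le\sa(s)\quad\mbox{almost everywhere}.
$$
Such a function is differentiable almost everywhere \cite{CC}, and its gradient is the density of the absolutely continuous part of its distributional derivative \cite[Theorem 3.83]{AFP}. Define
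\begin{equation}\label{ID}
\cI(\sy)=\iint_\triangle\sigma(\partial_r\sy,-\partial_s\sy)\,ds\,dr,\qquad
\cD(\sy)=\int_0^1\sa(s)\,ds-\int_0^{1-\kappa}\sy(s,1-\kappa-s)\,ds.
\end{equation}

\begin{theor}\label{th3}
Let the twists be ordered, and let the number of colors depend arbitrarily on $L$. Suppose that the numbers $A_i/L$ are uniformly bounded and that $A_{\lceil sL\rceil}/L\to\sa(s)$ almost everywhere. Then $\cI+\cD\log w$ attains its maximum on admissible functions, and every maximizer $\sy$ satisfies
\begin{equation}\label{main3}
\lim_{L\to\infty}\frac{\log\Lambda}{MN}=\frac{\cD(\sy)}{\kappa(1-\kappa)}.
\end{equation}
\end{theor}

For fields $h_1\ge\dots\ge h_n$ and densities $\rho_c=\lim m_c/L$, the profile $\sa$ is the step function equal to $(1-\kappa)h_c$ on consecutive intervals of lengths $\rho_c$.

\subsubsection*{\underline{Auxiliary Lemmas}}

Write a pattern as $Y(i,j)=y^{i+j}_i$, where $i\ge1$, $j\ge0$ and $i+j\le L$. Interlacing means that $Y$ is nonincreasing in $i$ and nondecreasing in $j$. The gaps $\al$ are the increments of $Y$ in $j$, and the gaps $\be$ are its decrements in $i$. For patterns in $GT(A)$ we have $A_{L-j}\le Y(i,j)\le A_i$.

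We write $Y_L\to\sy$ if the step functions $L^{-1}Y_L(\lceil sL\rceil,\lfloor rL\rfloor)$ converge to $\sy$ almost everywhere. By Helly's theorem every sequence of patterns has a subsequence converging to an admissible function. By monotonicity the convergence holds at every continuity point of $\sy$, also along sequences of points tending to it.

The restriction of $\sy$ to the segment $s+r=1-\kappa$ is monotone. Its continuity points are continuity points of $\sy$, since the nearby values of $\sy$ lie between values taken on the segment. Therefore
\begin{equation}\label{Dconv}
Y_L\to\sy\quad\Longrightarrow\quad L^{-2}\big(|y^L|-|y^N|\big)\to\cD(\sy).
\end{equation}

\begin{lemma}\label{L4}
If $Y_L\to\sy$, then $\limsup L^{-2}\cS(Y_L)\le\cI(\sy)$.
\end{lemma}

\Proof Put $\Phi=\Phi_1-\Phi_0$, which is $O(L)$ on every row. By (\ref{gauge}),
$$
F^+(y^k,y^{k-1})=E(y^k,y^{k-1})+\tfrac12\big(\Phi(y^k)-\Phi(y^{k-1})\big)+O(1).
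$$
The middle terms telescope, so $\cS=\sum_kE(y^k,y^{k-1})+O(L)$.

Place the gaps $\al$ and $\be$, divided by $L^2$, as point masses at their rescaled positions. These two measures converge vaguely in $\triangle$ to the distributional derivatives $\partial_r\sy$ and $-\partial_s\sy$. Divide $\triangle$ by a grid of mesh $\delta$ in the coordinates $(s,s+r)$, whose lines are null sets for both limit measures. Cutting the rows along the grid costs $O(L/\delta)$. The cells that meet the boundary of $\triangle$ contribute $O(\delta L^2)$.

Inside any other cell, each row has $m\sim\delta L$ pairs of gaps. Their means are $O(1/\delta)$, because the gaps of a whole row sum to $O(L)$. Theorem \ref{th2} holds for all sequences, and so uniformly for bounded means. Each such piece of a row thus contributes at most $m\,\sigma(\mbox{its mean gaps})+o(L)$.

By concavity of $\sigma$, a cell $B$ contributes to $\limsup L^{-2}\cS$ at most
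$$
|B|\;\sigma\Big(\frac{\partial_r\sy(B)}{|B|},\frac{-\partial_s\sy(B)}{|B|}\Big).
$$
As $\delta\to0$ the two arguments converge almost everywhere to the densities of the absolutely continuous parts. Bounded convergence completes the proof. $\blacksquare$

\begin{lemma}\label{L5}
For every admissible $\sy$ and $0<\delta<1/4$ there are patterns in $GT(A)$ such that
$$
\liminf L^{-2}\cS\ge\cI(\sy)-C\delta,\qquad \limsup\big|L^{-2}(|y^L|-|y^N|)-\cD(\sy)\big|\le\delta,
$$
where $C$ depends only on $t$.
\end{lemma}

\Proof The median of three monotone arrays is monotone. Hence
$$
Y^0_L(i,j)={\rm med}\Big\{A_{L-j},\ L\,\sy\Big(\frac{i-1/2}{L},\frac{j+1/4}{L}\Big),\ A_i\Big\}
$$
belongs to $GT(A)$, and $Y_L^0\to\sy$. We modify this pattern so that it is periodic on most of the region that contributes to $\cI$.

Let $X$ be the set of Lebesgue points of the integrand of $\cI$ at which $\sy$ is differentiable with both slopes nonzero. The integrand vanishes almost everywhere outside $X$. At a point of $X$ let $\ell$ be the affine approximation of $\sy$, and put $c=\min(1,\partial_r\ell,-\partial_s\ell)$. All sufficiently small squares $B$ centered at this point, of side $\rho<1$, satisfy
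$$
|\sy-\ell|\le\frac{c\,\delta\rho}{10}\ \mbox{ on the doubled square},\qquad
|B|\,\sigma(\partial_r\ell,-\partial_s\ell)\ge\iint_B\sigma(\partial_r\sy,-\partial_s\sy)-\delta|B|.
$$
By the Vitali covering theorem, finitely many disjoint squares of this kind cover $X$ up to measure $\delta$. For large $L$, monotonicity gives $|Y_L^0/L-\ell|\le c\,\delta\rho/5$ on each of them.

Let $B'\subset B$ be the concentric square of side $(1-2\delta)\rho$, and let $\varpi$ be $c$ times the $\ell^\infty$ distance to $B'$. Both functions $\ell\pm\varpi$ are monotone in the required directions. Inside $B$ replace $Y_L^0$ by
$$
{\rm med}\{L(\ell-\varpi),\ Y_L^0,\ L(\ell+\varpi)\}.
$$
This equals $Y^0_L$ near $\partial B$ and equals $L\ell$ on $B'$. So the new array lies in $GT(A)$, and its entries have moved by at most $\delta L$. Together with (\ref{Dconv}) this gives the second inequality. All terms $\phi_{rs}$ are nonnegative, and those inside $B'$ sum to $L^2|B'|\,\sigma(\partial_r\ell,-\partial_s\ell)+o(L^2)$. This gives the first. $\blacksquare$

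\subsubsection*{\underline{Proof of Theorem \ref{th3}}}

For $p>0$ put
$$
S_L(p)=L^{-2}\max_{GT(A)}\big[\cS(y)+p(|y^L|-|y^N|)\big],\qquad
S_\infty(p)=\sup_{\sy}\big[\cI(\sy)+p\,\cD(\sy)\big].
$$
Lemma \ref{L5} gives $\liminf S_L\ge S_\infty$. Now apply Lemma \ref{L4} and (\ref{Dconv}) to convergent subsequences of discrete maximizers. This shows that $S_L\to S_\infty$ and that the supremum is attained.

By the proof of Theorem \ref{th1}, $S_L'(p)=L^{-2}\log\Lambda$, evaluated at $w=e^p$. The matrix $K$ contains $MN$ vertices, and the logarithm of each vertex weight is locally Lipschitz in $p>0$. Hence the functions $S'_L$ are bounded and locally Lipschitz, uniformly in $L$. By the Arzel\`a-Ascoli theorem $S_\infty$ is continuously differentiable and $S_L'\to S_\infty'$.

A maximizer $\sy$ at $p=\log w$ gives an affine minorant of $S_\infty$ with slope $\cD(\sy)$, which touches it at this point. So $S'_\infty(\log w)=\cD(\sy)$, which is (\ref{main3}). $\blacksquare$

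\subsection{Arbitrary fields}

\begin{theor}\label{th4}
Fix $n$ and arbitrary real fields $h_1,\dots,h_n$. Let $a_c=Nh_c$ and $m_c/L\to\rho_c>0$. Put
$$
\hat\sa_c=(1-\kappa)h_c-\tau\big(\rho_1+\dots+\rho_{c-1}+\rho_c/2\big).
$$
Let $\hat\sa$ be the nonincreasing step function on $(0,1)$ obtained by arranging the values $\hat\sa_c$ on intervals of lengths $\rho_c$. Then (\ref{main3}) holds with $\sa$ equal to the derivative of the least concave majorant of
\begin{equation}\label{maj}
s\mapsto\int_0^s\hat\sa(s')\,ds'+\frac{\tau s^2}{2},\qquad 0\le s\le1.
\end{equation}
\end{theor}

\begin{example}\rm
For ordered fields the rule returns the step function described after Theorem \ref{th3}. For $n=2$ and $-\tau\le(1-\kappa)(h_1-h_2)\le0$ it returns a constant. Then $\sy$ is constant and the free energy is $\rho_1h_1+\rho_2h_2$. In this jammed regime the free energy is affine in the fields, and it is attained by keeping the two colors separated. The reflection of this interval about its midpoint is the Gallavotti-Cohen symmetry.
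\end{example}

\subsubsection*{\underline{Auxiliary Lemmas}}

Put $\hat a_c=a_c-\tau(m_1+\dots+m_{c-1}+m_c/2)$. Up to a common shift, this is the center of the string of numbers $A_i-\tau i$ belonging to color $c$.

\begin{lemma}\label{L6}
The eigenvalue $\Lambda$ depends only on the unordered collection of pairs $(m_c,\hat a_c)$.
\end{lemma}

\Proof The operators $T_i$ and $\Omega$ represent the extended affine Hecke algebra of $GL(L)$, and $K$ is the image of a fixed element of this algebra. The Bernstein generators are $X_i=t^{-i}Z_i^{-1}$, where
$$
Z_i=T_i\cdots T_{L-1}\,\Omega\,T_1^{-1}\cdots T_{i-1}^{-1}.
$$
Let $\eta$ be the word with $\eta_1\ge\dots\ge\eta_L$. From (\ref{R}) we get $Z_ie_\eta=e^{a_{\eta_i}}t^{L-2i+1}e_\eta$, that is,
$$
X_{L+1-i}\,e_\eta=e^{-(A_i-\tau i)}e_\eta .
$$
Also $T_ie_\eta=te_\eta$ whenever $\eta_i=\eta_{i+1}$.

The vector $e_\eta$ generates the module, whose dimension is $L!/\prod m_c!$. Hence the module is parabolically induced from a product of $n$ one-dimensional characters. The character belonging to color $c$ is determined by $(m_c,\hat a_c)$. The composition factors of an induced module do not change when the inducing factors are permuted, see \cite[Theorem 1.9]{Z} and \cite{GV}. So the spectrum of $K$ does not change either. $\blacksquare$

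\begin{lemma}\label{L7}
Suppose $0\le a_{c+1}-a_c\le\tau(m_c+m_{c+1})$. Merge the colors $c$ and $c+1$ into one color with twist $\bar a=(m_ca_c+m_{c+1}a_{c+1})/(m_c+m_{c+1})$, and let $\bar\Lambda$ be the new leading eigenvalue. Then
$$
(1-b)^{2L}\,\bar\Lambda\le\Lambda\le\bar\Lambda.
$$
\end{lemma}

\Proof Write $a_c=\bar a-s\,m_{c+1}$ and $a_{c+1}=\bar a+s\,m_c$, with $0\le s\le\tau$. At $s=0$ the two twists are equal, so $\Lambda=\bar\Lambda$. At $s=\tau$, exchanging the two pairs in Lemma \ref{L6} makes both twists equal to $\bar a$, so again $\Lambda=\bar\Lambda$. The entries of the powers of $K$ are positive combinations of exponentials in $s$. Hence $\log\Lambda$ is convex in $s$, and the upper bound follows.

For the lower bound, take a trajectory of the merged model with $k$ steps. In its initial word give the color $c$ to $m_c$ cyclically consecutive letters of the merged color, and the color $c+1$ to the others. Let these letters follow the trajectory without ever exchanging two of them. This is an injective lift to trajectories of the original model, and it preserves the cyclic order of the recolored letters.

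A vertex changes its weight only if the colors $c$ and $c+1$ meet there. In that case the weight $1$ is replaced by $1-b$ or $1-tb$, both of which are at least $1-b$. Only two pairs of letters can meet in this way, and each letter visits fewer than $L$ vertices in one step. The recolored letters cross the seam in cyclic order. So the total twist of the lift differs from that of the merged trajectory by an amount bounded independently of $k$. Summing over trajectories and letting $k\to\infty$ proves the bound. $\blacksquare$

\subsubsection*{\underline{Proof of Theorem \ref{th4}}}

By Lemma \ref{L6} we may reorder the colors, keeping the pairs $(m_c,\hat a_c)$, so that $\hat a_1\ge\dots\ge\hat a_n$. Then $a_{c+1}-a_c\le\tau(m_c+m_{c+1})/2$ for all $c$. If $a_c<a_{c+1}$ for some $c$, merge these two colors by Lemma \ref{L7}. The center of the new string is the weighted mean of the two old centers, so the centers remain ordered. After at most $n-1$ such steps the twists are ordered, and $\log\Lambda$ has changed by $O(nL)=o(MN)$.

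Each step replaces two consecutive linear pieces of the graph of $k\mapsto A_1+\dots+A_k$, which meet at a convex corner, by their chord. The final list $A$ therefore consists of the slopes of the least concave majorant of this graph. After rescaling, the graph is the function (\ref{maj}), built from $\hat a_c/L$ and $m_c/L$, with each convex parabolic piece replaced by its chord. The two functions have the same least concave majorant.

These majorants converge uniformly as $L\to\infty$, so their derivatives converge almost everywhere to $\sa$. Theorem \ref{th3} applies. $\blacksquare$

\section{Conclusion}

The duality between the colored six-vertex model and the Macdonald process determines the free energy of the former. At finite size the twists are the top row of a Gelfand-Tsetlin pattern, and the currents are generated by the position of an intermediate row. For large size the vertex model is dual to a limit shape problem for the classical RS action. Its surface tension $\sigma$ does not depend on the number of colors, the densities or the fields.

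The answer (\ref{main3}) is a concave variational problem with explicit data, and we have not solved it in closed form. In particular, for $n=2$ we have not matched it with the integral equation of \cite{BS,NK}. We proved that $\cD(\sy)$ is the same for all maximizers, but not that the maximizer is unique or regular. The free energy was defined on a cylinder whose length is sent to infinity first.

Two further limits deserve study. The limit $w\to1$ should give the multispecies ASEP, and the limit $t\to0$ should give the dual pair of the five-vertex and Goldfish models of \cite{GVZ}. It would also be interesting to find an analogue of Theorem \ref{th2} for the elliptic RS model.

\section*{Appendix A: an extremal problem for Green potentials}
\addcontentsline{toc}{section}{Appendix A: an extremal problem for Green potentials}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

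Here we prove Lemma \ref{L3}. For any $\nu$, the function $-V_\nu$ is subharmonic in $|z|<1/t$ and harmonic there off the conjugate of the support of $\nu$. It vanishes at the origin, its mean over $|z|=r$ is $\max(0,\log r)$, and it equals $\tau/2$ on $|z|=t^{-1/2}$. Its restriction to the circle of radius $r$ depends continuously on $r$ in $L^1$.

\paragraph{The extremal measure.} Consider the function $U$ of (\ref{U}) on the cylinder $\mathbb C/2\pi i\mathbb Z$. Since $\vartheta(\zeta+\omega)=-e^\zeta\vartheta(\zeta)$ and $\vartheta(\ga-\zeta)=\vartheta(\zeta+\tau)$, we have $U(\zeta+\omega)=tU(\zeta)$.

On the line ${\rm Re}\,\zeta=\ga/2$ we have $U=\vartheta/\bar\vartheta$, and each factor of $\vartheta$ has positive real part. Hence $U(\ga/2+ip)=e^{i\psi(p)}$, where $\psi$ is real analytic, odd, $2\pi$-periodic and nonconstant. Let $\nu_\ga$ be the law of $e^{-i\psi(p)}$ for uniform $p$. Its support is the arc $\{e^{i\theta}:|\theta|\le\theta_0\}$, with $\theta_0=\min(\pi,\max\psi)$.

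Let $|z|<1$, and consider the strip $\ga/2-\omega<{\rm Re}\,\zeta<\ga/2$. On its two boundary lines $|U|$ equals $1/t$ and $1$, and $U$ has winding number zero. So $U-z$ has winding number zero on both. The only pole in the strip is the simple pole $\zeta=-\tau$. Thus $U-z$ has exactly one zero $\zeta(z)$ there.

Let $J(s)$ be the mean of $\log|U-z|$ on the line ${\rm Re}\,\zeta=s$. Jensen's formula gives
$$
J(\ga/2)-J(\ga/2-\omega)=\big(\ga/2-{\rm Re}\,\zeta(z)\big)-\big(\ga/2+\tau\big).
$$
Using $|U(\zeta)-tz|=t\,|U(\zeta-\omega)-z|$, we obtain
\begin{equation}\label{Vcr}
V_{\nu_\ga}(z)=-\tau+J(\ga/2-\omega)-J(\ga/2)={\rm Re}\,\zeta(z).
\end{equation}
In particular $V_{\nu_\ga}(u)=\al_\ga(u)$ for $0<u<1$.

All but finitely many $\theta\in(-\theta_0,\theta_0)$ are values $\psi(p)$ with $\psi'(p)>0$. At the point $\ga/2+ip$ we then have $(\log U)'=\psi'(p)>0$. So $\zeta(re^{i\theta})$ tends to this point as $r\uparrow1$. By (\ref{Vcr}),
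\begin{equation}\label{arc}
V_{\nu_\ga}(e^{i\theta})=\ga/2\qquad\mbox{for almost all }|\theta|\le\theta_0.
\end{equation}

\paragraph{Comparison.} We use Baernstein's theorem \cite[Theorem A]{Ba}. If $v$ is subharmonic in an annulus $r_1<|z|<r_2$, then
$$
v^*(re^{i\theta})=\sup_{B\subset[0,2\pi],\ |B|=2\theta}\ \int_Bv(re^{ip})\,dp
$$
is subharmonic for $r_1<r<r_2$, $0<\theta<\pi$, and continuous for $r_1<r<r_2$, $0\le\theta\le\pi$.

Take $v=-V_\nu$, with $\nu$ as in Lemma \ref{L3}, and compare $v^*$ with the continuous function
$$
\tilde v(re^{i\theta})=-\int_{\pi-\theta}^{\pi+\theta}V_{\nu_\ga}(re^{ip})\,dp.
$$
Consider the upper half of the disc $|z|<t^{-1/2}$, slit along $\{e^{i\theta}:\pi-\theta_0\le\theta\le\pi\}$. In this domain $\tilde v$ is harmonic. Indeed, near each of its points the arc of integration avoids the support of $\nu_\ga$, and the Laplacian of $\tilde v$ in the coordinates $(\log r,\theta)$ is the integral of that of $-V_{\nu_\ga}$.

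The two functions agree for $\theta=0$, for $\theta=\pi$ and for $r=t^{-1/2}$, and both tend to zero at the origin. On the unit circle both potentials have mean zero, and $V_\nu\le\ga/2$ almost everywhere. Passing to complements of the sets $B$ and using (\ref{arc}), we find on the slit
$$
v^*(e^{i\theta})\le(\pi-\theta)\ga=\tilde v(e^{i\theta}).
$$
By the maximum principle $v^*\le\tilde v$ in the whole half disc.

Take $r=u<1$, where the means are again zero, and pass to complements once more. For every $0<\delta<\pi$ this gives
$$
\int_{-\delta}^{\delta}V_\nu(ue^{ip})\,dp\le\int_{-\delta}^{\delta}V_{\nu_\ga}(ue^{ip})\,dp.
$$
Dividing by $2\delta$ and letting $\delta\to0$ yields $V_\nu(u)\le V_{\nu_\ga}(u)=\al_\ga(u)$. $\blacksquare$

\end{document}
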